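\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[left=2.5cm, right=2.5cm, top=3cm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{defi}[lem]{Definition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{\textsc{Brochette Potentials and the Necessity of Convexity\\ in Stochastic Homogenization}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\partial_t u=\eps\Delta u+G(Du)+V(x/\eps)$ in dimension $d\geq2$, for a Hamiltonian $G$ with power growth. When $G$ is convex and superlinear, it is known to homogenize for every stationary ergodic potential $V$. We prove the converse: every non-convex $G$ admits a smooth, bounded, stationary ergodic potential for which homogenization fails. In particular, quasiconvex viscous Hamilton--Jacobi equations need not homogenize. The same holds for every non-zero constant diffusion matrix, and for first-order equations when the potential may depend on time. The potential is the sum of a periodic function and of a field built from independent weights attached to whole lines, as in Brochette first-passage percolation.
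\end{abstract}
\emph{Keywords :} Stochastic homogenization, Hamilton--Jacobi equations, convexity, Brochette model.\\
\emph{AMS classification :} 35B27, 35F21, 60K37.

\section{Introduction}

\subsection{Stochastic homogenization in the convex setting}

The homogenization of Hamilton--Jacobi equations in random media is a continuous counterpart of the shape theorem of first-passage percolation. It was first established for convex first-order equations by Souganidis \cite{Sou99} and by Rezakhanlou and Tarver \cite{RT00}.

Let $A$ be a symmetric positive semidefinite $d\times d$ matrix. Let $G:\R^d\to\R$ be a continuous function such that, for some constants $m,c,C>0$,
\begin{equation}\label{growth}
\forall p\in\R^d,\qquad c|p|^m-C\leq G(p)\leq C(1+|p|^m).
\end{equation}
We call \emph{potential} a random smooth function $V$ on $\R\times\R^d$ whose law is invariant and ergodic under the translations of $\R\times\R^d$, and such that $V$ and each of its derivatives are bounded by deterministic constants. A potential is \emph{static} if it does not depend on the first variable, which is time. For $\eps>0$ and a bounded uniformly continuous function $g$, consider
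\begin{equation}\label{HJ}
\partial_t u^\eps=\eps\tr(AD^2u^\eps)+G(Du^\eps)+V\Big(\frac t\eps,\frac x\eps\Big)\quad\text{in }(0,\infty)\times\R^d,\qquad u^\eps(0,\cdot)=g.
\end{equation}
This problem has a unique viscosity solution which is bounded and uniformly continuous on each set $[0,T]\times\R^d$, and the comparison principle holds in this class (see \cite{CIL92} for the theory). We say that \emph{homogenization holds} if there is a deterministic continuous function $\bar H$ such that, almost surely and for every $g$, $u^\eps$ converges locally uniformly as $\eps\to0$ to the solution of $\partial_t u=\bar H(Du)$ with initial datum $g$.

When $G$ is convex, $u^\eps$ is the value of a control problem and the subadditive ergodic theorem applies. This leads to the following result.

\begin{theo}[\cite{LS05,KRV06,AT14,Sch09}]\label{th:convex}
Assume that $G$ is convex and satisfies \eqref{growth} with $m>1$. Then homogenization holds for every static potential. If $A=0$, it holds for every potential.
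\end{theo}

Much work has gone into weakening the convexity assumption. The main positive results are the following.
\begin{itemize}
\item For $A=0$ and static potentials, Armstrong and Souganidis \cite{AS13} replaced convexity by (a mildly strict form of) \emph{quasiconvexity}, which means that the sublevel sets of $G$ are convex.
\item In dimension one and for static potentials, convexity can be dropped. See \cite{ATY16,Gao16} for $A=0$ and \cite{DKY24,Dav24} for $A>0$.
\item Armstrong and Cardaliaguet \cite{AC18} treated non-convex positively homogeneous Hamiltonians in media with a finite range of dependence.
\end{itemize}
In the other direction, Ziliotto \cite{Zil17} found a non-convex first-order equation in the plane which does not homogenize. Feldman and Souganidis \cite{FS17} extended his example to all first-order equations in which $G$ has a strict saddle point, and Feldman, Fermanian and Ziliotto \cite{FFZ21} gave a viscous example. None of these Hamiltonians is quasiconvex. Kosygina and Yilmaz \cite{KY23} then showed that viscosity can destroy quasiconvexity: in a periodic medium, $\bar H$ may fail to be quasiconvex although $G$ is.

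To our knowledge, it has remained open whether quasiconvex viscous equations always homogenize in dimension $d\geq2$. We answer this question, and more generally we determine the superlinear Hamiltonians satisfying \eqref{growth} for which the conclusion of Theorem \ref{th:convex} holds.

\subsection{Brochette potentials}

In Brochette first-passage percolation, introduced by Marivain \cite{Mar25}, the lines of the lattice receive i.i.d.\ weights, and every edge inherits the weight of its line. The key observation of \cite{Mar25} is that the lines of smallest weight near the origin act as highways. A path reaches such a line at a negligible cost and then follows it, so that a set of lines of density zero determines the time constant.

A non-convex equation describes a game between two players instead of a control problem. We give the vertical lines to one player and the horizontal lines to the other, and we let the smaller weight win at each crossing.

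\begin{defi}[Brochette field]\label{def:W}
Let $(\tau_i)_{i\in\Z}$ and $(\tau'_j)_{j\in\Z}$ be independent random variables, uniform on $[0,1]$. We view $\tau_i$ as the weight of the line $\{x_1=i\}$ and $\tau'_j$ as the weight of the line $\{x_2=j\}$. Set $s_{ij}=-1$ if $\tau_i<\tau'_j$ and $s_{ij}=1$ otherwise. Fix a smooth function $\varrho\geq0$ supported in $(-\frac34,\frac34)$ with $\sum_{i\in\Z}\varrho(\cdot-i)=1$. The \emph{Brochette field} is
$$
W(x_1,x_2)=\sum_{i,j\in\Z}s_{ij}\,\varrho(x_1-i)\varrho(x_2-j).
$$
\end{defi}

We have $|W|\leq1$, and $\varrho=1$ on $[-\frac14,\frac14]$. Hence $W=-1$ along a vertical line until it meets a horizontal line of smaller weight, and $W=1$ along a horizontal line until it meets a vertical line of smaller weight.

\subsection{The results}

Our main result says that no non-convex Hamiltonian satisfies the conclusion of Theorem \ref{th:convex}.

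\begin{theo}\label{th:main}
Let $d\geq2$, and let $G$ be a continuous non-convex function satisfying \eqref{growth} for some $m>0$. There exist a potential $V$, which is static if $A\neq0$, a function $g\in C_c^\infty(\R^d)$, and constants $T,\gamma>0$ and $c_-<c_+$ with the following properties.
\begin{enumerate}[label=\alph*)]
\item Almost surely,
$$
\liminf_{\eps\to0}u^\eps(T,0)\leq c_-<c_+\leq\limsup_{\eps\to0}u^\eps(T,0).
$$
\item For all small enough $\eps$,
$$
\P\big(u^\eps(T,0)\leq c_-\big)\geq\frac\gamma2\qquad\text{and}\qquad\P\big(u^\eps(T,0)\geq c_+\big)\geq\frac\gamma2.
$$
\end{enumerate}
\end{theo}

By b), homogenization fails even in probability, and along every subsequence. Together with Theorem \ref{th:convex}, we obtain a characterization of convexity.

\begin{coro}
Let $d\geq2$, and let $G$ be continuous and satisfy \eqref{growth} with $m>1$.
\begin{itemize}
\item If $A\neq0$, homogenization holds for every static potential if and only if $G$ is convex.
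\item If $A=0$, homogenization holds for every potential if and only if $G$ is convex.
\end{itemize}
\end{coro}

\begin{rem}
The functions $|p|^m$ with $0<m<1$ and $|p|^2+10\log(1+|p|^2)$ are increasing in $|p|$, hence quasiconvex, but they are not convex. Theorem \ref{th:main} applies to them. Thus the theorem of \cite{AS13} extends neither to viscous equations, even with diffusion in a single direction, nor to time-dependent potentials.
\end{rem}

\begin{rem}
By the results recalled above, the first statement of the corollary fails for $d=1$ and also for $A=0$. Our potential has a large amplitude and is not mixing. Theorem \ref{th:main} says nothing about media with a finite range of dependence.
\end{rem}

The proof uses several earlier ideas. Competing horizontal and vertical segments at all scales are due to Ziliotto \cite{Zil17}, and barriers built on a saddle point appear in \cite{FS17}; see also \cite{FFZ21}. Here the segments are produced by the lines of record weight of \cite{Mar25}. That a periodic potential can spoil quasiconvexity is the observation of \cite{KY23}. The main new point is that a periodic potential can turn \emph{any} non-convex $G$ into a Hamiltonian with a saddle. The article is organized as follows.
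\begin{itemize}
\item In Section \ref{sec:saddle} we show that some average $H$ of translates of $G$ has a saddle point.
\item In Section \ref{sec:periodic} we construct a periodic potential under which $G$ behaves like $H$.
\item In Section \ref{sec:highways} we add the Brochette field and prove Theorem \ref{th:main}.
\item The appendix contains a standard construction of periodic functions with a prescribed gradient distribution.
\end{itemize}

\section{Saddle points of averaged Hamiltonians}\label{sec:saddle}

The function $G$ may have no critical point other than its minimum. The aim of this section is to create a saddle point by averaging. The idea is that the growth condition allows us to cancel a gradient with translates of $G$ taken far away, at almost no cost for the Hessian. We begin with the plane.

\begin{lem}\label{lem:saddle}
Let $G:\R^2\to\R$ be continuous, non-convex, and satisfy \eqref{growth}. There exist a compactly supported probability measure $\nu$ with mean zero and a point $p_0\in\R^2$ such that $H(p)=\int G(p+q)\,\nu(dq)$ is smooth and
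$$
DH(p_0)=0,\qquad\det D^2H(p_0)<0.
$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:saddle}]
Let $\mathcal C$ be the set of functions $p\mapsto\int G(p+q)f(q)\,dq$, where $f\in C_c^\infty(\R^2)$ is non-negative and not identically zero. These functions are smooth and bounded below. The set $\mathcal C$ is stable under sums, positive multiples and translations. Therefore
$$
\mathcal S=\{D^2F(p):F\in\mathcal C,\ p\in\R^2\}=\{D^2F(0):F\in\mathcal C\}
$$
is stable under sums and positive multiples.

\paragraph{Cancelling a gradient.} We first show that:
\begin{equation}\label{cancel}
\text{for all }v\in\R^2\text{ and }\alpha>0,\text{ some }F\in\mathcal C\text{ satisfies }DF(0)=v\text{ and }|D^2F(0)|\leq\alpha.
\end{equation}
Fix a smooth probability density $\rho$ supported in the unit ball, and set for $L\geq1$
$$
F_L(z)=L^{-m}\int G(Lq)\rho(q-z)\,dq.
$$
Choose $r>1$ with $c(r-1)^m\geq3C+2$. By \eqref{growth} we have $F_L(0)\leq2C$, and $F_L(z)\geq c(r-1)^m-C$ for $|z|=r$. Thus
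\begin{equation}\label{well}
F_L(z)\geq F_L(0)+2\qquad\text{for }|z|=r.
\end{equation}
Moreover $L^{-m}|G(Lq)|\leq C(1+|q|^m)$. Differentiating $\rho$ under the integral, we get $|D^2F_L|\leq K$ on $\{|z|\leq r\}$, with $K$ independent of $L$.

Since $\mathcal C$ is stable under positive multiples, it suffices to prove \eqref{cancel} for $|v|\leq1/r$. By \eqref{well}, the minimum of $F_L(z)-v\cdot z$ over $\{|z|\leq r\}$ is attained at an interior point $z_L$, and $DF_L(z_L)=v$. The function
$$
F(p)=LF_L\Big(z_L+\frac pL\Big)=L^{-1-m}\int G(p+q)\,\rho\Big(\frac qL-z_L\Big)\,dq
$$
belongs to $\mathcal C$ and satisfies $DF(0)=v$ and $|D^2F(0)|\leq K/L$. Taking $L$ large gives \eqref{cancel}.

\paragraph{Finding an indefinite Hessian.} By \eqref{well}, the function $F_1(z)-|z|^2/r^2$ has a local minimum. Since $F_1\in\mathcal C$, the set $\mathcal S$ contains a positive definite matrix. Next, the mollifications of $G$ belong to $\mathcal C$ and converge to $G$ pointwise, so one of them, say $F_*$, is not convex. Hence $\mathcal S$ contains a matrix $N$ with a negative eigenvalue.

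Suppose that no element of $\mathcal S$ has a negative determinant. Then every element of $\mathcal S$ is positive or negative semidefinite. Let $P\in\mathcal S$ be positive definite. The segment from $N$ to $P$ lies in $\mathcal S$, so it is covered by the two closed cones of semidefinite matrices. It is connected and meets both cones, so it meets their intersection $\{0\}$. Thus every positive definite element of $\mathcal S$ is a multiple of $N$. If $X\in\mathcal S$, then $P+tX$ is such an element for small $t>0$. It follows that $\mathcal S\subset\R P$.

In particular, after a linear change of variables, $D^2F_*$ is everywhere a multiple of the identity. This means $\partial_{12}F_*=0$ and $\partial_{11}F_*=\partial_{22}F_*$. Differentiating these identities shows that all third derivatives of $F_*$ vanish. So $F_*$ is a non-convex quadratic polynomial, which is impossible since it is bounded below.

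\paragraph{Conclusion.} We have found an element of $\mathcal C$ whose Hessian at $0$ has a negative determinant. Adding to it a function given by \eqref{cancel}, with $\alpha$ small, we obtain $F(p)=\int G(p+q)f(q)\,dq$ in $\mathcal C$ with $DF(0)=0$ and $\det D^2F(0)<0$. We may normalize $f$ to be a probability density. Let $p_0$ be its mean, and set $\nu(dq)=f(q+p_0)\,dq$. Then $\nu$ has mean zero and $H(p)=F(p-p_0)$.
\end{proof}

We now return to dimension $d$. Under a change of variables $\tilde x_i=\xi_i\cdot x$, where $(\xi_1,\dots,\xi_d)$ is a basis, Equation \eqref{HJ} keeps its form: $G$ becomes $\tilde p\mapsto G(\sum_i\tilde p_i\xi_i)$ and $A$ becomes $(\xi_i\cdot A\xi_j)_{i,j}$. Neither the assumptions nor the conclusion of Theorem \ref{th:main} are affected. We identify $\R^2$ with the span of $e_1$ and $e_2$ in $\R^d$.

\begin{prop}\label{prop:saddle}
Let $G$ be as in Theorem \ref{th:main}. After a linear change of variables, there exist $p_0\in\R^d$, $b\in(0,\frac12]$, $\eta>0$ and a compactly supported probability measure $\nu$ on $\R^2$ with mean zero such that the following holds. The continuous function $H(p)=\int G(p+q)\,\nu(dq)$ and the number $h=H(p_0)$ satisfy
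\begin{align}
H(p_0+se_1)&\leq h\quad\text{for }|s|\leq b,& H(p_0\pm be_1)&\leq h-2\eta,\label{down}\\
H(p_0+se_2)&\geq h\quad\text{for }|s|\leq b,& H(p_0\pm be_2)&\geq h+2\eta.\label{up}
\end{align}
Moreover, if $A\neq0$, then
\begin{equation}\label{nonres}
k\cdot Ak>0\qquad\text{for all }k\in\Z^2\setminus\{0\}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:saddle}]
There is an affine line on which $G$ is not convex. Let $p_*$ be a point of this line, and let $E$ be a two-dimensional subspace containing its direction. If $A\neq0$, we choose $E$ so that it also contains a vector $\xi$ with $\xi\cdot A\xi>0$.

The function $q\mapsto G(p_*+q)$ on $E$ satisfies \eqref{growth} with other constants. Lemma \ref{lem:saddle} provides a measure $\nu$ on $E$ and a point $p_0\in p_*+E$ at which the restriction of $H$ to $p_*+E$ has zero gradient and an indefinite Hessian. Choose $\xi_1,\xi_2\in E$ on which this Hessian is respectively negative and positive. These conditions are open, and they force $\xi_1$ and $\xi_2$ to be linearly independent.

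If $A\neq0$, the set $\{\xi\in E:\xi\cdot A\xi=0\}$ is a subspace of dimension at most one. We may assume that it contains neither $\xi_1$ nor $\xi_2$. After multiplying $\xi_2$ by a positive number chosen outside a countable set, it contains no non-zero integer combination of $\xi_1$ and $\xi_2$.

Complete $(\xi_1,\xi_2)$ into a basis and change variables as above. Then \eqref{nonres} holds. Taylor's formula gives \eqref{down} and \eqref{up} if we take first $b$ and then $\eta$ small enough.
\end{proof}

From now on we work in these coordinates. We fix $p_0,b,\eta,\nu,H$ and $h$, and we let $B$ be the closed ball of radius $1$ around $p_0$.

\section{The periodic part of the potential}\label{sec:periodic}

In this section we realize the averaging of Section \ref{sec:saddle} inside the equation. A large and rapidly oscillating potential forces the gradient of the solution to oscillate with a distribution close to $\nu$, and so $G$ is replaced by $H$. We state this for smooth test functions, since nothing more will be needed. The proof is an instance of the perturbed test function method of Evans \cite{Eva89}.

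\begin{prop}\label{prop:periodic}
For every $\kappa>0$ there is a smooth function $V_0$ of $(t,x_1,x_2)$, which is $1$-periodic in each variable and independent of $t$ if $A\neq0$, with the following property. Let $\varphi:\R^d\to\R$ be smooth and satisfy, everywhere,
\begin{equation}\label{admissible}
D\varphi\in B,\qquad|D^2\varphi|\leq1,\qquad|D^3\varphi|\leq1.
\end{equation}
Then there is a smooth function $z$ on $\R\times\R^d$ with $|z|\leq1$ such that $w=\varphi+z$ satisfies
\begin{equation}\label{perturbed}
\Big|\partial_tw-\tr(AD^2w)-G(Dw)-V_0+\tr(AD^2\varphi)+H(D\varphi)\Big|\leq\kappa.
\end{equation}
Every translate of $V_0$ has the same property.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:periodic}]
By Lemma \ref{lem:laminate}, there is a smooth $\Z^2$-periodic function $\chi$ on $\R^2$ such that
$$
\forall p\in B,\qquad\Big|\int_{[0,1]^2}G(p+\nabla\chi(y))\,dy-H(p)\Big|\leq\frac\kappa4.
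$$
By the Stone--Weierstrass theorem, there are an integer $N$ and a real function
$$
f(y,p)=\sum_{k\in\Z^2,\ \lVert k\rVert_\infty<N}f_k(p)\,e^{2\pi ik\cdot y},
$$
whose coefficients $f_k$ are polynomials, such that
\begin{equation}\label{SW}
|f(y,p)-G(p+\nabla\chi(y))|\leq\frac\kappa4\qquad\text{on }\R^2\times B.
\end{equation}
Integrating in $y$, we obtain $|f_0-H|\leq\kappa/2$ on $B$.

Set $\omega=0$ if $A\neq0$, and $\omega=(1,N)$ if $A=0$. On functions of $y\in\R^2$, consider the operator
$$
\mathcal L=\omega\cdot\nabla_y-\sum_{i,j=1}^2A_{ij}\,\partial_{y_i}\partial_{y_j}.
$$
It multiplies $e^{2\pi ik\cdot y}$ by $\ell(k)=2\pi i\,\omega\cdot k+4\pi^2k\cdot Ak$. We have $\ell(k)\neq0$ whenever $0<\lVert k\rVert_\infty<N$. This follows from \eqref{nonres} if $A\neq0$, and from $k_1+Nk_2\neq0$ if $A=0$. Thus
$$
\zeta(y,p)=\sum_{0<\lVert k\rVert_\infty<N}\frac{f_k(p)}{\ell(k)}\,e^{2\pi ik\cdot y}
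$$
is a smooth real function, periodic in $y$, and $\mathcal L\zeta=f-f_0$.

Let $\delta$ be the inverse of a large integer. We define
$$
y=y(t,x)=\frac{(x_1,x_2)}{\delta}+\frac{t\,\omega}{\delta^2},\qquad V_0(t,x)=\frac1\delta\,(\mathcal L\chi)(y),\qquad z(t,x)=\delta\chi(y)+\delta^2\zeta(y,D\varphi(x)).
$$
The function $V_0$ has the required periodicity, and it does not depend on $t$ if $A\neq0$. The chain rule gives
\begin{align*}
Dw&=D\varphi+\nabla\chi(y)+O(\delta),\\
\partial_tw-\tr(AD^2w)&=-\tr(AD^2\varphi)+\frac1\delta(\mathcal L\chi)(y)+(\mathcal L\zeta)(y,D\varphi)+O(\delta).
\end{align*}
The error terms are uniform in $(t,x)$ and in all $\varphi$ satisfying \eqref{admissible}. Hence the quantity inside the absolute value in \eqref{perturbed} equals
$$
\big(f(y,D\varphi)-G(Dw)\big)+\big(H(D\varphi)-f_0(D\varphi)\big)+O(\delta).
$$
By \eqref{SW} and the uniform continuity of $G$ on compact sets, its modulus is at most $\frac34\kappa+o(1)$ as $\delta\to0$, uniformly in $\varphi$. For $\delta$ small enough we therefore have \eqref{perturbed} and $|z|\leq1$. The last assertion holds because \eqref{admissible} is invariant under translations.
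\end{proof}

\section{Highways}\label{sec:highways}

We can now prove Theorem \ref{th:main}. A vertical line of record weight will support a supersolution which grows more slowly than $ht$, and a horizontal line of record weight will support a subsolution which grows faster. We first check that each kind of record occurs at infinitely many scales.

\begin{lem}\label{lem:records}
Let $0<\gamma<1$. For real $n\geq1$, consider the events
$$
E_n^-=\Big\{\min_{|i|\leq\gamma n}\tau_i<\min_{|j|\leq n}\tau'_j\Big\},\qquad E_n^+=\Big\{\min_{|j|\leq\gamma n}\tau'_j<\min_{|i|\leq n}\tau_i\Big\}.
$$
Then $\P(E_n^\pm)\to\gamma/(1+\gamma)$ as $n\to\infty$. Almost surely, each of $E_n^-$ and $E_n^+$ occurs for infinitely many integers $n$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:records}]
By symmetry it suffices to consider $E_n^-$. Each of the weights involved is equally likely to be the smallest one, so
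$$
\P(E_n^-)=\frac{2\lfloor\gamma n\rfloor+1}{2\lfloor\gamma n\rfloor+2\lfloor n\rfloor+2}\longrightarrow\frac\gamma{1+\gamma}.
$$
By Fatou's lemma, $\limsup_nE_n^-$ has positive probability. Almost surely, all weights are positive and both minima tend to $0$. Hence, for any fixed $k$, both minima are eventually attained at indices of modulus larger than $k$. Up to a null set, $\limsup_nE_n^-$ is therefore a tail event, and Kolmogorov's zero--one law concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Set $\kappa=\eta/10$. Choose $\theta\in(0,b]$ such that
\begin{equation}\label{modulus}
|H(p)-H(p')|\leq\kappa\qquad\text{for all }p,p'\in B\text{ with }|p-p'|\leq\theta.
\end{equation}

\paragraph{Profiles of the barriers.} Fix a smooth, even, convex function $\Lambda$ on $\R$ with $\Lambda(0)=0$ and $\Lambda'=1$ on $[\frac14,\infty)$. Then $|s|-\frac14\leq\Lambda(s)\leq|s|$. For $l\in\{1,2\}$, let $x^{(l)}\in\R^{d-1}$ be the vector $x$ with its $l$-th coordinate removed. For $a\in\R$ and $R\geq2$, define
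$$
\psi_{l,a}(x)=bR\,\Lambda\Big(\frac{x_l-a}R\Big)+\theta\sqrt{R^2+|x^{(l)}|^2}.
$$
Its gradient has the form
\begin{equation}\label{gradient}
D\psi_{l,a}(x)=se_l+v,\qquad|s|\leq b,\quad|v|\leq\theta,\qquad\text{with }|s|=b\text{ if }|x_l-a|\geq\frac R4.
\end{equation}
Since $\theta\leq b\leq\frac12$, we also have
\begin{equation}\label{size}
\psi_{l,a}(x)\geq\theta\big(|x_l-a|+|x^{(l)}|\big)-\frac R8,\qquad\psi_{l,a}(0)\leq|a|+R.
\end{equation}
The second and third derivatives of $\psi_{l,a}$ are $O(1/R)$, uniformly in $x$ and $a$. We fix an integer $R\geq2$ so large that the functions $p_0\cdot x\pm\psi_{l,a}(x)$ satisfy \eqref{admissible} and that
\begin{equation}\label{flat}
|\tr(AD^2\psi_{l,a})|\leq\kappa.
\end{equation}

\paragraph{Construction of the potential.} Let $V_0$ be given by Proposition \ref{prop:periodic}, and let $W$ be the Brochette field. Let $(S,U_1,U_2)$ be uniform on $[0,1)\times[0,R)^2$ and independent of the weights. We set
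$$
V(t,x)=V_0(t+S,x_1+U_1,x_2+U_2)+\eta\,\widetilde W(x),\qquad\widetilde W(x)=W\Big(\frac{x_1+U_1}R,\frac{x_2+U_2}R\Big).
$$
This function and its derivatives are bounded by deterministic constants, and it does not depend on $t$ if $A\neq0$.

Let us check stationarity and ergodicity. The translations in $(t,x_1,x_2)$ by elements of $\Z\times(R\Z)^2$ preserve $V_0$ and act on $\widetilde W$ by shifting the two sequences of weights. This action preserves the law of the weights. It is ergodic, since the simultaneous shift of both sequences is a Bernoulli shift. The field $V$ is a factor of the suspension of this action, with the remaining coordinates acting trivially. It is therefore stationary and ergodic.

\paragraph{Choice of the constants.} Let $g\in C_c^\infty(\R^d)$ be equal to $p_0\cdot x$ for $|x|\leq1$. Let $M$ be a deterministic upper bound for $\sup|\tr(AD^2g)|+\sup|G(Dg)|+\sup|V|$. For $\eps\leq1$, the functions $g+Mt$ and $g-Mt$ are a supersolution and a subsolution of \eqref{HJ}, so $|u^\eps-g|\leq Mt$. We put
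$$
T=\frac{\theta}{4(M+|h|+\eta)},\qquad\gamma=\frac{\min(1,\eta T)}{8R},\qquad c_\pm=\Big(h\pm\frac\eta4\Big)T.
$$
Write $n=1/\eps$ and $u(t,x)=n\,u^\eps(t/n,x/n)$. Then $u$ is a viscosity solution of
\begin{equation}\label{micro}
\partial_tu=\tr(AD^2u)+G(Du)+V(t,x),
\end{equation}
and
\begin{equation}\label{apriori}
|u(t,x)-p_0\cdot x|\leq Mt\qquad\text{for }|x|\leq n.
\end{equation}
We will show that, for all $n$ larger than a deterministic constant,
\begin{equation}\label{goal}
u^\eps(T,0)\leq c_-\ \text{ on }E_n^-,\qquad\qquad u^\eps(T,0)\geq c_+\ \text{ on }E_n^+.
\end{equation}
Since $\gamma/(1+\gamma)>\gamma/2$, both parts of the theorem follow from \eqref{goal} and Lemma \ref{lem:records}.

\paragraph{A vertical highway.} Assume that $E_n^-$ occurs. There is an index $i$ with $|i|\leq\gamma n$ such that $s_{ij}=-1$ for all $|j|\leq n$. Let
$$
a=Ri-U_1,\qquad Q=\Big\{x\in\R^d:\ |x_1|<\frac n2,\ |x^{(1)}|<\frac n2\Big\}.
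$$
The set $Q$ is contained in the ball of radius $n$. For large $n$ we have $|a|\leq R\gamma n+R\leq n/4$, and Definition \ref{def:W} gives
$$
\widetilde W(x)=-1\qquad\text{for all }x\in Q\text{ with }|x_1-a|\leq\frac R4.
$$
Let $\varphi(x)=p_0\cdot x+\psi_{1,a}(x)$. We claim that
\begin{equation}\label{slow}
H(D\varphi)+\eta\widetilde W\leq h-\eta+\kappa\qquad\text{in }Q.
\end{equation}
Indeed, by \eqref{gradient} and \eqref{modulus}, $H(D\varphi)\leq H(p_0+se_1)+\kappa$. If $|x_1-a|\leq R/4$, then $H(p_0+se_1)\leq h$ by \eqref{down}, and $\widetilde W=-1$. Otherwise $|s|=b$, so that $H(p_0+se_1)\leq h-2\eta$, and $\widetilde W\leq1$. This proves \eqref{slow}.

Let $z$ be associated with $\varphi$ by Proposition \ref{prop:periodic}, applied to the translate of $V_0$ which appears in $V$. Define
$$
\overline w(t,x)=\varphi(x)+z(t,x)+R+\Big(h-\frac\eta2\Big)t.
$$
By \eqref{perturbed}, \eqref{flat} and \eqref{slow}, we have for $x\in Q$
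$$
\partial_t\overline w-\tr(AD^2\overline w)-G(D\overline w)-V\ \geq\ h-\frac\eta2-H(D\varphi)-\eta\widetilde W-2\kappa\ \geq\ \frac\eta2-3\kappa\ >\ 0.
$$
So $\overline w$ is a smooth strict supersolution of \eqref{micro} in $(0,\infty)\times Q$.

We now compare $u$ and $\overline w$ on the parabolic boundary of $[0,Tn]\times\overline Q$. By \eqref{size}, and since $|z|\leq1$ and $R\geq2$,
$$
\overline w(t,x)\geq p_0\cdot x+\theta\big(|x_1-a|+|x^{(1)}|\big)-(|h|+\eta)t.
$$
In view of \eqref{apriori}, this gives $u\leq\overline w$ at $t=0$. If $x\in\partial Q$, then $|x_1-a|+|x^{(1)}|\geq n/4$. For $t\leq Tn$, the choice of $T$ ensures that $\theta n/4\geq(M+|h|+\eta)t$. Hence
$$
\overline w(t,x)\geq p_0\cdot x+Mt\geq u(t,x)\qquad\text{on }[0,Tn]\times\partial Q.
$$
Since $u$ is a viscosity subsolution and $\overline w$ is a smooth strict supersolution, it follows that $u\leq\overline w$ on $[0,Tn]\times\overline Q$. We evaluate this at $(Tn,0)$, using \eqref{size} and $R\gamma\leq\eta T/8$:
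$$
u(Tn,0)\ \leq\ |a|+2R+1+\Big(h-\frac\eta2\Big)Tn\ \leq\ 3R+1+\Big(h-\frac{3\eta}8\Big)Tn.
$$
For large $n$ the right-hand side is at most $c_-n$. This is the first half of \eqref{goal}.

\paragraph{A horizontal highway.} Assume now that $E_n^+$ occurs. There is an index $j$ with $|j|\leq\gamma n$ such that $s_{ij}=1$ for all $|i|\leq n$. This time we take
$$
a=Rj-U_2,\qquad Q=\Big\{|x_2|<\frac n2,\ |x^{(2)}|<\frac n2\Big\},\qquad\varphi(x)=p_0\cdot x-\psi_{2,a}(x).
$$
We have $\widetilde W=1$ at the points of $Q$ where $|x_2-a|\leq R/4$. Using \eqref{up} in place of \eqref{down}, we obtain $H(D\varphi)+\eta\widetilde W\geq h+\eta-\kappa$ in $Q$. With $z$ associated with this $\varphi$, the function
$$
\underline w(t,x)=\varphi(x)+z(t,x)-R+\Big(h+\frac\eta2\Big)t
$$
therefore satisfies, for $x\in Q$,
$$
\partial_t\underline w-\tr(AD^2\underline w)-G(D\underline w)-V\ \leq\ -\frac\eta2+3\kappa\ <\ 0.
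$$
By \eqref{size},
$$
\underline w(t,x)\leq p_0\cdot x-\theta\big(|x_2-a|+|x^{(2)}|\big)+(|h|+\eta)t.
$$
As before, \eqref{apriori} gives $\underline w\leq u$ on the parabolic boundary of $[0,Tn]\times\overline Q$, and hence on the whole cylinder. For large $n$ we conclude that
$$
u(Tn,0)\ \geq\ -3R-1+\Big(h+\frac{3\eta}8\Big)Tn\ \geq\ c_+n.
$$
This proves \eqref{goal}, and the theorem follows.
\end{proof}

\appendix
\section{Appendix}

The next lemma comes from the classical construction of laminates in the calculus of variations (see for instance \cite{Dac08}). We include a proof of the form used in Section \ref{sec:periodic}.

\begin{lem}\label{lem:laminate}
Let $\nu$ be a compactly supported probability measure on $\R^2$ with mean zero. Let $G:\R^d\to\R$ be continuous, let $B\subset\R^d$ be compact, and let $\alpha>0$. There is a smooth $\Z^2$-periodic function $\chi$ on $\R^2$ such that
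$$
\sup_{p\in B}\Big|\int_{[0,1]^2}G(p+\nabla\chi(y))\,dy-\int G(p+q)\,\nu(dq)\Big|\leq\alpha.
$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:laminate}]
Cut the support of $\nu$ into pieces of small diameter, and move the mass of each piece to its barycentre. This preserves the mean, and it changes the second integral by an arbitrarily small amount, uniformly in $p\in B$. We may thus assume that $\nu$ gives masses $\lambda_1,\dots,\lambda_J>0$ to distinct points $q_1,\dots,q_J$. We prove the following statement by induction on $J$.

\medskip
\noindent\emph{There is a constant $K=K(\nu)$ such that, for every non-empty bounded open set $O\subset\R^2$ and every $\beta>0$, some $\chi\in C_c^\infty(O)$ satisfies $|\nabla\chi|\leq K$ and}
$$
|\{y\in O:\nabla\chi(y)=q_i\}|\geq(\lambda_i-\beta)|O|\qquad\text{for }1\leq i\leq J.
$$
The lemma follows by taking $O=(0,1)^2$ and $\beta$ small, and extending $\chi$ periodically.

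If $J=1$, then $q_1=0$ and we take $\chi=0$. Let $J\geq2$. We may assume that $q_J\neq0$. Write $\lambda=\lambda_J$ and $\xi=q_J/(1-\lambda)$. Since $\nu$ has mean zero, the barycentre of its other atoms is $\bar q=-\lambda\xi$.

Let $\beta'>0$ be small. By mollification, there is a smooth $1$-periodic function $\sigma$ with $|\sigma'|\leq1$ such that $\sigma'=1-\lambda$ on an open interval of length $\lambda-\beta'$ and $\sigma'=-\lambda$ on an open interval of length $1-\lambda-\beta'$. Let $\phi\in C_c^\infty(O)$ take values in $[0,1]$ and be equal to $1$ on an open set of measure at least $(1-\beta')|O|$. Set
$$
\chi_1(y)=\frac1k\,\phi(y)\,\sigma(k\,\xi\cdot y).
$$
For large $k$ we have $|\nabla\chi_1|\leq|\xi|+1$. Moreover, by the Riemann--Lebesgue lemma, there are then disjoint open sets $O',O''\subset O$ such that
$$
\nabla\chi_1=q_J\text{ on }O',\quad|O'|\geq(\lambda-3\beta')|O|,\qquad\nabla\chi_1=\bar q\text{ on }O'',\quad|O''|\geq(1-\lambda-3\beta')|O|.
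$$
The measure $\nu'$ giving mass $\lambda_i/(1-\lambda)$ to $q_i-\bar q$, for $i<J$, has mean zero. Apply the induction hypothesis to $\nu'$, $O''$ and $\beta'$, and call $\chi_2$ the resulting function. The gradient of $\chi=\chi_1+\chi_2$ is bounded by $|\xi|+1+K(\nu')$. It equals $q_J$ on $O'$ and, for $i<J$, it equals $q_i$ on a set of measure at least $(\frac{\lambda_i}{1-\lambda}-\beta')|O''|$. Taking $\beta'$ small enough completes the induction.
\end{proof}

\end{document}
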